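\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{The optimal target dimension for conformal Grushin spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which Euclidean spaces contain a bi-Lipschitz copy of a conformal Grushin space satisfying Romney's H\"older condition. The space $\R^n$ with line element $d_E(\cdot,Y)^{-\beta}ds_E$, $0<\beta<1$, embeds in $\R^N$ if and only if $N\ge n$ and the Assouad dimension of $Y$ is less than $(1-\beta)N$. For $n\geq2$, the least dimension that serves for all $Y$ is $\lceil n/(1-\beta)\rceil$. The main step is to show that every closed set in $\R^N$ obeying this dimension bound is snowflaked, with exponent $1-\beta$, by a quasisymmetric self-map of $\R^N$. In particular, $(\R^n,|\cdot|^\theta)$, $0<\theta<1$, embeds in $\R^N$ exactly when $N>n/\theta$. We also show that the H\"older condition cannot be weakened to quasisymmetry.
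\end{abstract}

\section{Introduction}\label{sec:intro}

The bi-Lipschitz embedding problem asks whether a metric space can be placed in a Euclidean space and, if so, how small the dimension can be. We answer the second question for the conformal Grushin spaces of Romney \cite{Romney}. Given a nonempty closed set $Y\subset\R^n$ and $\beta\in(0,1)$, the {\it $(Y,\beta)$-Grushin space} is $\R^n$ with the length metric $d_Y$ of the line element $d_E(\cdot,Y)^{-\beta}ds_E$, where the subscript $E$ means Euclidean. It satisfies the {\it H\"older condition} with constant $H$ if
\[
d_Y(x,y)\le H|x-y|^{1-\beta}\qquad\text{for all }x,y\in\R^n.
\]
Using a criterion of Seo \cite{Seo}, Romney proved that such a space embeds in a Euclidean space whose dimension is an unspecified function of $n$, $\beta$ and $H$ \cite[Thm. 1.1]{Romney}. When $Y$ is a line in the plane, the optimal dimension was found by Wu \cite{Wu} for $\beta=1/2$ and by Romney and Vellis \cite{RV} for all $\beta$. Their result is carried over to snowflake lines in \cite[Thm. 5.1]{Romney}, and higher-dimensional Grushin spaces with singular hyperplanes are studied in \cite{Wu2}. Our main result gives the optimal dimension for every $Y$. We write $\dim_A$ for Assouad dimension.

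\begin{thm}\label{thm:main}
Let $Y\subset\R^n$ be nonempty and closed, let $\beta\in(0,1)$, and assume that the $(Y,\beta)$-Grushin space satisfies the H\"older condition. This space admits a bi-Lipschitz embedding in $\R^N$ if and only if
\[
N\ge n\qquad\text{and}\qquad \dim_AY<(1-\beta)N .
\]
\end{thm}

\begin{cor}\label{cor:uniform}
Let $n\ge2$, $\beta\in(0,1)$ and $N=\lceil n/(1-\beta)\rceil$. Every $(Y,\beta)$-Grushin space with $Y\subset\R^n$ that satisfies the H\"older condition embeds in $\R^N$, with bi-Lipschitz constant depending only on $n$, $\beta$ and $H$. One of these spaces does not embed in $\R^{N-1}$.
\end{cor}

Both statements follow from a theorem about arbitrary closed sets, in which no H\"older condition is assumed. Put
\[
\Delta_{Y,\beta}(x,y)=\frac{|x-y|}{(|x-y|+d_E(x,Y))^{\beta}},\qquad \Delta_{Y,\beta}(x,x)=0 .
\]

\begin{thm}\label{thm:snowflake}
For a nonempty closed set $Y\subset\R^N$ and $\beta\in(0,1)$, the following are equivalent:
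\begin{itemize}
\item[(1)] $\dim_AY<(1-\beta)N$.
\item[(2)] The snowflake $(Y,|\cdot|^{1-\beta})$ admits a bi-Lipschitz embedding in $\R^N$.
\item[(3)] There are a homeomorphism $\Phi$ of $\R^N$ and a constant $C$ such that
\begin{equation}\label{equ:main}
C^{-1}\Delta_{Y,\beta}(x,y)\le|\Phi(x)-\Phi(y)|\le C\Delta_{Y,\beta}(x,y)\quad\text{for all }x,y\in\R^N.
\end{equation}
\end{itemize}
If $Y$ is $(K,s)$-homogeneous (see Section \ref{sec:assouad}) with $s<(1-\beta)N$, then $C$ depends only on $N,\beta,K,s$.
\end{thm}

Taking $Y=\R^n\subset\R^N$ shows that, for $0<\theta<1$, the snowflake $(\R^n,|\cdot|^\theta)$ embeds in $\R^N$ if and only if $N>n/\theta$. The case $n=1$ is due to Assouad \cite{Assouad}. David and Toro \cite{DT} obtained $N=n+1$ for $\theta$ close to $1$. Naor and Ren \cite{NR} recently obtained $N=O(n/\theta)$ with a universal bound on the distortion; we make no attempt at such a bound. When $Y$ is a line, maps as in (3) are constructed in \cite{Wu,RV}.

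A map satisfying \eqref{equ:main} is quasisymmetric. For $N\geq2$ it is therefore quasiconformal, and the absolute value of its Jacobian is comparable to $d_E(\cdot,Y)^{-N\beta}$ almost everywhere. Thus Theorem \ref{thm:snowflake} solves the quasiconformal Jacobian problem \cite{BHS} affirmatively for these weights under condition (1). The answer for general $A_1$ weights is negative, by an example of Bishop \cite{Bishop1} built on a non-porous carpet, although the associated metrics do embed in some Euclidean space by a theorem of Semmes \cite{Semmes}.

It is asked in \cite[Sec. 5]{Romney} how far the H\"older condition can be relaxed. We will see that it is automatic when $\dim_AY<(1-\beta)n$. We do not characterize embeddability in its absence, but we show that the most natural weakening fails.

\begin{thm}\label{thm:example}
For all $n\ge2$ and $\beta\in(0,1)$ there is a closed discrete set $Y\subset\R^n$ such that the identity $(\R^n,d_E)\to(\R^n,d_Y)$ is quasisymmetric, so that $(\R^n,d_Y)$ is doubling, and yet $(\R^n,d_Y)$ has no bi-Lipschitz embedding in any Euclidean space.
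\end{thm}

The map $\Phi$ is built one scale at a time, and the difficulty is to keep its distortion from accumulating. We correct the first $N-1$ columns of the derivative by corrugations, following Nash \cite{Nash} and Kuiper \cite{Kuiper}. There is no normal direction left for the last column. To correct it we use a function of small amplitude whose gradient is nearly $e_N$ on $Y$, akin to the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP}. Such functions exist after a random perturbation of $Y$ and a large linear stretch. The stretch creates distortion, but one stretch permits many corrections, which together remove more than it created. (Compare \cite{Bishop2}, where large distortion achieves on a carpet what small distortion cannot.) This gives $\Phi$ for all $\beta$ below a threshold that depends only on $N$ and the dimension of $Y$. Composing such maps then yields the sharp range.

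Section \ref{sec:background} collects preliminary facts. The random perturbation is carried out in Section \ref{sec:ramps} and the corrections in Section \ref{sec:distortion}. Theorem \ref{thm:snowflake} is proved in Section \ref{sec:snowflake}, Theorem \ref{thm:main} and Corollary \ref{cor:uniform} in Section \ref{sec:embedding}, and Theorem \ref{thm:example} in Section \ref{sec:holder}.

\section{Background}\label{sec:background}

\subsection{Notation}
Throughout, $\theta=1-\beta$ and $U_r(Y)=\{x:d_E(x,Y)<r\}$. We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ for $a\lesssim b\lesssim a$. Matrices and derivatives carry their operator norms, $DF^{-1}$ is the inverse of the matrix $DF$, and $y\otimes z=yz^T$. The direction $e_N$ is called {\it vertical}.

A {\it diffeomorphism} is always a $C^\infty$ diffeomorphism of $\R^N$. By Hadamard's theorem, a smooth map $F:\R^N\to\R^N$ with $\|DF^{-1}\|$ bounded is a diffeomorphism. A diffeomorphism is {\it supported in} $U$ if the closure of the set of points it moves lies in $U$; it then maps $U$ onto itself. Cutoff functions between two neighborhoods of a set are obtained by mollifying an indicator function. They take values in $[0,1]$, and their derivative bounds do not depend on the set.

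\begin{lemm}\label{lemm:metric}
We always have $d_Y\ge\Delta_{Y,\beta}$. Under the H\"older condition, $d_Y\le3\max\{1,H\}\Delta_{Y,\beta}$.
\end{lemm}
\begin{proof}
Put $t=|x-y|$ and $d=d_E(x,Y)$. Any path from $x$ to $y$ has an initial arc of Euclidean length $t$, on which $d_E(\cdot,Y)\le t+d$. This gives the first claim. If $d\ge2t$, then $d_E(\cdot,Y)\ge(t+d)/3$ on the segment $[x,y]$, so $d_Y(x,y)\le3\Delta_{Y,\beta}(x,y)$. If $d<2t$, then $t^\theta\le3\Delta_{Y,\beta}(x,y)$ and the H\"older condition applies.
\end{proof}

\subsection{Assouad dimension and porosity}\label{sec:assouad}
A set $Y$ is {\it $(K,s)$-homogeneous} if, whenever $0<r\le R$, its intersection with any ball of radius $R$ can be covered by $K(R/r)^s$ balls of radius $r$. This property is invariant under dilations. The infimum of the possible $s$ is $\dim_AY$. If $|f(x)-f(y)|\simeq|x-y|^\theta$ on $Y$, then $f(Y)$ is $(K',s/\theta)$-homogeneous, quantitatively, and $\dim_Af(Y)=\theta^{-1}\dim_AY$.

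A set $Y\subset\R^n$ is {\it $c$-porous} if every ball $B(x,r)$ contains a point at distance at least $cr$ from $Y$. In that case there is $l=l(c,n)$ such that, when any cube is cut into $l^n$ equal cubes, one of them misses $Y$. By iteration, $Y$ is $(K,s)$-homogeneous for some $K$ and $s<n$ depending only on $c$ and $n$.

\begin{lemm}\label{lemm:porous}
(a) The H\"older condition implies that $Y$ is $(4H)^{-1/\beta}$-porous.

(b) If $(Y,|\cdot|^\theta)$ has a bi-Lipschitz embedding $f$ in $\R^N$, then $\dim_AY<\theta N$.
\end{lemm}
\begin{proof}
(a) Join $x$ to a point at distance $r$ by a path of Grushin length at most $2Hr^\theta$. Its initial arc of Euclidean length $r/2$ contains a point where $d_E(\cdot,Y)^{-\beta}\le4Hr^{-\beta}$.

(b) It suffices to show that $f(Y)$ is porous. Let $L$ be a bi-Lipschitz constant, and suppose that every point of $B(x,r)$ is within $r/(8k)$ of $f(Y)$. Approximating $k+1$ equally spaced points of a segment of length $r$, we find $y_0,\dots,y_k\in Y$ with $|f(y_j)-f(y_{j+1})|\le2r/k$ and $|f(y_0)-f(y_k)|\ge r/2$. Then $(r/2L)^{1/\theta}\le|y_0-y_k|\le k(2Lr/k)^{1/\theta}$. This is false once $k$ is large in terms of $L$ and $\theta$.
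\end{proof}

\subsection{The local lemma}
We need the following form of the Lov\'asz local lemma, a tool also used for snowflake embeddings by Naor and Neiman \cite{NN}.

\begin{thm}[{\cite[Cor. 5.1.2]{AS}}]\label{thm:LLL}
Consider countably many independent random variables with values in a compact cube, and countably many open events, each determined by finitely many of the variables. Suppose that each event has probability at most $p_0$ and shares variables with at most $D$ others. If $ep_0(D+1)\le1$, then for some value of the variables none of the events occurs.
\end{thm}
The cited statement concerns finitely many events. The version above follows by compactness of the product of the cubes.

\section{Ramps along the singular set}\label{sec:ramps}

\begin{defi}
A {\it $(\mu,h,\rho)$-ramp} for $Z\subset\R^N$ is a smooth function $v:\R^N\to\R$ such that
\begin{itemize}
\item[(1)] $|v|\le h$ and $\|D^2v\|\le1/\rho$;
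\item[(2)] $\nabla v$ is everywhere within $\mu$ of the segment $[0,e_N]$;
\item[(3)] $|\nabla v-e_N|\le\mu$ on $U_\rho(Z)$.
\end{itemize}
\end{defi}

A ramp remains one if $\mu$ or $h$ is increased or $\rho$ is decreased. Under a dilation, $h$ and $\rho$ scale as lengths. For $\Lambda\ge1$, let
\[
T=T_\Lambda:(x_1,\dots,x_N)\mapsto(\Lambda x_1,\dots,\Lambda x_{N-1},x_N).
\]

\begin{lemm}\label{lemm:onescale}
For each $s<N$ there is an integer $\nu=\nu(N,s)$ with the following property. Let $Y\subset\R^N$ be $(K,s)$-homogeneous, let $0<\epsilon<1$ and $h>0$, let $m$ be an integer that is sufficiently large in terms of $N,s,K,\epsilon$, and put $\Lambda=m^\nu$. Then there is a diffeomorphism $X$ with
\[
|X-\id|\le h,\qquad\|DX-I\|\le\epsilon,\qquad\|D^2X\|\le\Lambda/h,
\]
such that $TX(Y)$ has a $(3/m,h,2h/\Lambda^2)$-ramp.
\end{lemm}
\begin{proof}
Choose an integer $k$ with $k(N-s)\ge3$, and put $\nu=k+4$ and $w=m^k$. After a dilation we may assume that $h=2m^2w$, so that $\Lambda=m^2h/2$. Constants $C$ in this proof are independent of $m$.

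Fix a smooth function $\psi$ that equals $1$ on $[-\frac12,\frac12]^N$ and is supported in $(-1,1)^N$. Let $\xi_q$, $q\in\Z^N$, be independent and uniformly distributed in $[-c,c]^N$, and set
\[
\xi(x)=w\sum_{q}\psi(x/w-q)\,\xi_q,\qquad X=(\id+\xi)^{-1}.
\]
We take $c=c(N,\epsilon)$ so small that $|\xi|\le w$, $\|D\xi\|\le\epsilon/2$ and $\|D^2\xi\|\le1$ for all values of the $\xi_q$. Then $X$ satisfies the three stated bounds, since $\|D^2X\|\le8$.

Call $p\in\Z^N$ {\it bad} if $d_E(p+\xi(p),Y)<4+2\sqrt N$. Choose $q$ with $\psi(p/w-q)=1$. Conditionally on the variables other than $\xi_q$, the point $p+\xi(p)$ is uniformly distributed in a cube of side $2cw$. By homogeneity, $p$ is therefore bad with probability at most $Cw^{s-N}\le Cm^{-3}$.

Let $B_p$ be the open event that at least $m$ of the $m^2$ points $p+2wje_N$, $0\le j<m^2$, are bad. The values of $\xi$ at these points depend on disjoint sets of variables. Hence
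\[
\mathbb P(B_p)\le\binom{m^2}{m}(Cm^{-3})^m\le(C/m)^m .
\]
Each $B_p$ shares variables with at most $(4h+1)^N$ others, a number polynomial in $m$. For large $m$, Theorem \ref{thm:LLL} lets us fix the $\xi_q$ so that no $B_p$ occurs. Any $h$ consecutive lattice points on a vertical line split into $2w$ progressions of the above form, so at most $h/m$ of them are bad.

Let $f$ be a cutoff function equal to $1$ on $U_1(X(Y))$ and supported in $U_2(X(Y))$. Since $X^{-1}$ is $2$-Lipschitz, rounding the coordinates of a point in the support of $f$ produces a bad lattice point. A vertical segment of length $h$ thus meets this support in length at most $h/m+1\le2h/m$. Define
\[
v_0(x)=\int_0^hf(x-te_N)\Big(1-\frac th\Big)\,dt .
\]
Then $0\le v_0\le h$ and $|\nabla v_0|+\|D^2v_0\|\le Ch$. Integration by parts gives
\[
\partial_Nv_0(x)=f(x)-\frac1h\int_0^hf(x-te_N)\,dt,
\]
so $|\partial_Nv_0-f|\le2/m$. Put $v=v_0\circ T^{-1}$. The horizontal part of $\nabla v$ has length at most $Ch/\Lambda\le1/m$, and hence $|\nabla v-(f\circ T^{-1})e_N|\le3/m$. Since $T^{-1}$ is $1$-Lipschitz, $f\circ T^{-1}=1$ on $U_1(TX(Y))$ and $\|D^2v\|\le Ch$. Finally, $2h/\Lambda^2\le\min\{1,1/(Ch)\}$ for large $m$. So $v$ is the required ramp.
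\end{proof}

It is essential that the same exponent $\nu$ works for any number of scales.

\begin{lemm}\label{lemm:manyscales}
Let $Y$, $\nu$ and $\Lambda=m^\nu$ be as above, with $m$ sufficiently large in terms of $N,s,K$ and a given integer $J$. Let $h_1,\dots,h_J>0$ satisfy $h_{j+1}\le\Lambda^{-4}h_j$. Then there is a diffeomorphism $X$ with
\[
|X-\id|\le2h_1,\qquad\|DX-I\|\le1/4,\qquad\|D^2X\|\le\Lambda^2/h_J,
\]
such that $TX(Y)$ has a $(3/m,h_j,h_j/\Lambda^2)$-ramp for every $j$.
\end{lemm}
\begin{proof}
Choose $\epsilon$ with $(1+\epsilon)^J\le5/4$. Put $Y_0=Y$, let $X_j$ be given by Lemma \ref{lemm:onescale} for $Y_{j-1}$ and $h_j$, and put $Y_j=X_j(Y_{j-1})$. The derivative of $X_j\circ\dots\circ X_1$ is within $1/4$ of $I$, so all the $Y_j$ are $(K',s)$-homogeneous with $K'=K'(K,N)$. The map $X=X_J\circ\dots\circ X_1$ obeys the stated bounds by the chain rule. Each point of $TX(Y)$ is within $\Lambda\sum_{i>j}h_i\le h_j/\Lambda^2$ of $T(Y_j)$. Hence the ramp found for $T(Y_j)$ serves for $TX(Y)$ once its last parameter is halved.
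\end{proof}

\section{Reducing distortion near the singular set}\label{sec:distortion}

In this section $Z\subset\R^N$ is any nonempty set, and ``large'' means large in terms of $N$ alone. For a field $A$ of $N\times N$ matrices and a diffeomorphism $F$, write $F^*A(x)=A(F(x))DF(x)$. Our first lemma lengthens one column of $A$ and makes it nearly orthogonal to the preceding columns.

\begin{lemm}\label{lemm:column}
There is $c=c(N)\geq1$ such that the following holds for all large $P$. Let $1\le i\le N$ and $L\le P$, and let $A$ be a $C^1$ field on $U_r(Z)$ with
\[
\|A\|,\|A^{-1}\|\le P,\qquad\|DA\|\le1/r,\qquad3|Ae_i|\le L .
\]
If $i<N$, put $\rho=r/2$. If $i=N$, assume that $Z$ has a $(P^{-c},P^{-c}r,\rho)$-ramp with $\rho\le r/2$. Then there is a diffeomorphism $F$, supported in $U_r(Z)$, with
\[
|F-\id|\le r/P,\qquad\|DF\|,\|DF^{-1}\|\le P^c,\qquad\|D^2F\|\le P^c/\rho,
\]
such that at each point of $U_\rho(Z)$:
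\begin{itemize}
\item[(1)] $|F^*Ae_j-Ae_j|\le1/P$ for $j\ne i$;
\item[(2)] $|F^*Ae_i-W|\le|Ae_i|+1$ for some vector $W$ with $L/2\le|W|\le L$ and $|\langle W,Ae_j\rangle|\le1$ for all $j<i$.
\end{itemize}
\end{lemm}
\begin{proof}
By scaling, assume $r=1$. We first work with a single matrix $B$ such that $\|B\|,\|B^{-1}\|<2P$ and $2|Be_i|<L$. Put $\alpha=1/|B^{-T}e_i|$ and $u=\alpha B^{-T}e_i$. Then $u$ is a unit vector orthogonal to all columns of $B$ except the $i$-th, and
\begin{equation}\label{equ:dual}
(B^{-1}y)_i=\langle y,u\rangle/\alpha\quad(y\in\R^N),\qquad\frac1{2P}\le\alpha=\langle Be_i,u\rangle\le\frac L2 .
\end{equation}

If $i=N$, put $W=Lu$. If $i<N$, let $u'$ be the normalized component of $Be_N$ orthogonal to $Be_1,\dots,Be_{i-1}$, and note that $u'\perp u$. Define a $2\pi$-periodic loop by
\[
g=\sqrt{L^2/\alpha^2-1},\qquad p(t)=\frac1{1+g^2\sin^2t},
\]
\[
W(t)=L\big(p(t)\,u+g\sin t\,\sqrt{p(t)}\;u'\big).
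\]
Then $|W|^2=L^2(p^2+1-p)\in[\frac34L^2,L^2]$. The mean of $p$ is $(1+g^2)^{-1/2}=\alpha/L$ and the coefficient of $u'$ is odd, so the mean of $W$ is $\alpha u$. In both cases $W\perp Be_j$ for $j<i$. Set
\[
\gamma=B^{-1}(W-\alpha u),\qquad\text{and, if $i<N$,}\qquad\Gamma(B,t)=\int_0^t\gamma(B,t')\,dt' .
\]
The function $\Gamma$ is periodic in $t$. We have $\langle W,u\rangle\ge\alpha^2/L$, so \eqref{equ:dual} gives
\[
\det(I+\tau\gamma\otimes e_i)=1-\tau+\tau\langle W,u\rangle/\alpha\ge\alpha/L\ge1/(2P^2)\qquad(0\le\tau\le1).
\]
The vector $\gamma$ is obtained from $L$, $\sin t$ and the entries of $B$ by a bounded number of arithmetic operations and square roots. Every denominator and radicand is bounded below by a fixed negative power of $P$. Hence there is $c_1=c_1(N)\ge1$ such that $P^{c_1}$ bounds $\gamma$, $\Gamma$, their first and second derivatives in $(B,t)$, and the norms of $(I+\tau\gamma\otimes e_i)^{\pm1}$.

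Put $\eta=P^{-c_1-3}$, $\omega=P^{2c_1+4}$ and $c=3c_1+5$. Mollifying $A$ at scale $\eta$ gives a smooth field $B(x)$ on $U_{7/8}(Z)$ with $\|B-A\|\le\eta$, $\|DB\|\le1$ and $\|D^2B\|\le C/\eta$. Its values satisfy the conditions imposed above. Let $\chi$ be a cutoff function equal to $1$ on $U_{1/2}(Z)$ and supported in $U_{3/4}(Z)$, let $v$ be the ramp when $i=N$, and define
\[
F(x)=\begin{cases}x+\omega^{-1}\chi(x)\,\Gamma(B(x),\omega x_i)&\text{if }i<N,\\ x+\chi(x)\,v(x)\,\gamma(B(x))&\text{if }i=N.\end{cases}
\]
In both cases, differentiation gives $\|D^2F\|\le P^c/\rho$ and
\[
|F-\id|\le\eta,\qquad\|DF-(I+\tau\gamma\otimes e_i)\|\le\eta .
\]
Here $\gamma$ is evaluated at $B(x)$ and, if $i<N$, at $t=\omega x_i$. The number $\tau=\tau(x)$ lies in $[0,1]$ and equals $1$ on $U_\rho(Z)$. Thus $\|DF\|,\|DF^{-1}\|\le2P^{c_1}$, and $F$ is a diffeomorphism.

On $U_\rho(Z)$ we have $\|A\circ F-B\|\le2\eta$. So $F^*A$ is within $2\eta P^{c_1}+P\eta\le3P^{-3}$ of
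\[
B(I+\gamma\otimes e_i)=B+(W-\alpha u)\otimes e_i .
\]
This matrix agrees with $B$ outside the $i$-th column. That column is $W+(Be_i-\alpha u)$, and $|Be_i-\alpha u|\le|Be_i|$ by \eqref{equ:dual}. Since $\|B-A\|\le\eta$, (1) and (2) follow.
\end{proof}

\begin{lemm}\label{lemm:conformal}
There is an integer $a_0=a_0(N)$ such that the following holds for all large $Q$. Let $A$ be a $C^1$ field on $U_r(Z)$ with $\|A\|,\|A^{-1}\|\le Q$ and $\|DA\|\le1/r$. Assume that $Z$ has a $(Q^{-a_0},Q^{-a_0}r,\rho)$-ramp with $\rho\le Q^{-a_0}r$. Then there is a diffeomorphism $\Psi$, supported in $U_r(Z)$, with
\[
|\Psi-\id|\le r,\qquad\|D\Psi\|,\|D\Psi^{-1}\|\le Q^{a_0},\qquad\|D^2\Psi\|\le Q^{a_0}/\rho,
\]
such that on $U_\rho(Z)$ the singular values of $\Psi^*A$ lie in $[Q^2/3,2Q^2]$.
\end{lemm}
\begin{proof}
Put $L=P_1=Q^2$, $r_1=r$, $P_{i+1}=P_i^{c+1}$ and $r_{i+1}=P_i^{-2c-2}r_i$. Starting with $A_0=A$, apply Lemma \ref{lemm:column} for $i=1,\dots,N$ to $A_{i-1}$, with parameters $P_i,r_i$. Call the resulting map $F_i$, and put $A_i=F_i^*A_{i-1}$.

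The hypotheses hold at each stage. The bounds on $A_{i-1}$ follow from the chain rule. By (1), $|A_{i-1}e_i|\le Q+1\le L/3$ on $U_{r_i}(Z)$. Since $P_N$ and $r/r_N$ are fixed powers of $Q$, the given ramp serves at the last stage if $a_0$ is large enough. After enlarging $a_0$, the map $\Psi=F_1\circ\dots\circ F_N$ has the stated bounds, and $\Psi^*A=A_N$.

Fix a point of $U_\rho(Z)$. Let $y_1,\dots,y_N$ be the columns of $A_N$ there, and let $W_i$ be the vector from stage $i$. By (1) and (2), $|y_i-W_i|\le Q+3$, and $|\langle W_i,y_j\rangle|\le N+1$ for $j<i$. Therefore the Gram matrix of the vectors $y_i/Q^2$ is within $C(N)/Q$ of a diagonal matrix with entries in $[\frac14,1]$.
\end{proof}

\begin{defi}
A diffeomorphism $G$ is {\it $(S,M,r)$-regular along $Z$} if, on $U_r(Z)$, the singular values of $DG$ lie in $[S,MS]$ and $\|D^2G\|\le S/r$.
\end{defi}

Regularity persists when $M$ is increased or $r$ is decreased. In the next lemma $M$ is arbitrary, and the ramp required does not depend on it. Put $a=2a_0+3$.

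\begin{lemm}\label{lemm:reduce}
Let $Q$ be large and let $G$ be $(S,M,r)$-regular along $Z$. Assume that $Z$ has a $(Q^{-a},Q^{-a}r,\rho)$-ramp with $\rho\le Q^{-a}r$. Then there is a diffeomorphism $\Psi$, supported in $U_r(Z)$, with $|\Psi-\id|\le r$ and $\|D\Psi\|,\|D\Psi^{-1}\|\le Q^a$, such that $G\circ\Psi$ is
\[
\big(SQ^2/3,\ 6+6M/Q,\ Q^{-a}\rho/M\big)\text{-regular along }Z .
\]
\end{lemm}
\begin{proof}
We may assume $S=1$. On $U_r(Z)$, truncate the singular values of $DG$ by setting
\[
A=\big((DG^TDG)^{-1}+Q^{-2}I\big)^{-1/2}.
\]
On an eigenvector of $DG^TDG$ with eigenvalue $\sigma^2$, where $1\le\sigma\le M$, the matrix $A$ acts as multiplication by $\sigma(1+\sigma^2/Q^2)^{-1/2}$. Hence $\|A\|,\|A^{-1}\|\le Q$ and
\begin{equation}\label{equ:truncate}
|Ay|\le|DG\,y|\le(1+M/Q)|Ay|\qquad(y\in\R^N).
\end{equation}
The derivative of $(DG^TDG)^{-1}$ has norm at most $2/r$. The formula $B^{-1/2}=\frac2\pi\int_0^\infty(B+t^2I)^{-1}dt$ shows that $B\mapsto B^{-1/2}$ has derivative of norm at most $Q^3/2$ at symmetric matrices $B\ge Q^{-2}I$. So $\|DA\|\le Q^3/r$.

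Let $\Psi$ be given by Lemma \ref{lemm:conformal} with $r/Q^3$ in place of $r$. For $x\in U_\rho(Z)$, apply \eqref{equ:truncate} at the point $\Psi(x)$. It shows that the singular values of $D(G\circ\Psi)(x)$ lie in $[Q^2/3,\,2Q^2(1+M/Q)]$. Moreover,
\[
\|D^2(G\circ\Psi)(x)\|\le Q^{2a_0}/r+MQ^{a_0}/\rho\le MQ^a/\rho .\qedhere
\]
\end{proof}

\section{Snowflaking homeomorphisms}\label{sec:snowflake}

We now show that a map can be stretched along $Y$ with no net increase in distortion. Note that the exponent $b$ below is independent of $K$.

\begin{prop}\label{prop:step}
For each $s<N$ there is $b=b(N,s)\ge2$ with the following property. For each $K$ there are $Q>1$, $M_*\geq1$ and $S_*\ge Q$, depending only on $N,s,K$, such that if $Y\subset\R^N$ is $(K,s)$-homogeneous and $G$ is $(1,M_*,1)$-regular along $Y$, then $G\circ\Psi$ is $(S_*,M_*,Q^{-b})$-regular along $Y$ for some diffeomorphism $\Psi$ supported in $U_1(Y)$ with
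\[
|\Psi-\id|\le1,\qquad\|D\Psi\|,\|D\Psi^{-1}\|\le Q^b .
\]
\end{prop}
\begin{proof}
Put $\lambda=(a+1)\nu$ and $J=3\lambda+1$. These depend only on $N$ and $s$. Let $Q$ be an integer that is sufficiently large in terms of $N,s,K$, and set
\[
m=Q^{a+1},\qquad\Lambda=m^\nu=Q^\lambda,\qquad M_*=\Lambda^2 .
\]
Define $r_0=1/\Lambda$ and, for $1\le j\le J$,
\[
h_j=Q^{-a}r_{j-1},\qquad\rho_j=h_j/\Lambda^2,\qquad r_j=Q^{-a}\rho_j/\Lambda^3 .
\]
Let $X$ be given by Lemma \ref{lemm:manyscales}, and put $Z=TX(Y)$. Since $3/m\le Q^{-a}$, the set $Z$ has a $(Q^{-a},Q^{-a}r_{j-1},\rho_j)$-ramp for each $j$.

We have $T^{-1}(U_{r_0}(Z))\subset U_{r_0+2h_1}(Y)\subset U_{1/2}(Y)$. So $G_0=G\circ T^{-1}$ is $(1/\Lambda,\Lambda^3,r_0)$-regular along $Z$. Applying Lemma \ref{lemm:reduce} $J$ times, we obtain maps $G_j=G_{j-1}\circ\Psi_j$ that are $(S_j,M_j,r_j)$-regular along $Z$, where
\[
S_j=(Q^2/3)^j/\Lambda,\qquad M_0=\Lambda^3,\qquad M_j=6+6M_{j-1}/Q\le\Lambda^3 .
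\]
By induction $M_j\le12+(6/Q)^j\Lambda^3$. The choice of $J$ gives $M_J\le12+6^J/Q\le13$.

Let $\chi$ be a cutoff function equal to $1$ on $U_{1/2}(Y)$ and supported in $U_1(Y)$, and put $\widetilde X=\id+\chi\,(X-\id)$. Then $\|D\widetilde X-I\|\le1/4+Ch_1\le1/2$. Define
\[
\Psi=T^{-1}\circ\Psi_1\circ\dots\circ\Psi_J\circ T\circ\widetilde X .
\]
This diffeomorphism is supported in $U_1(Y)$, and it moves points by at most $2h_1+\sum_jr_j\le1$. Also $\|D\Psi\|,\|D\Psi^{-1}\|\le2\Lambda Q^{aJ}$.

On $U_{r_J/(2\Lambda)}(Y)$ we have $G\circ\Psi=G_J\circ T\circ X$, and $T\circ X$ maps this set into $U_{r_J}(Z)$. On it, the singular values of $D(G\circ\Psi)$ therefore lie in $[S_J/2,17\Lambda S_J]$, and
\[
\|D^2(G\circ\Psi)\|\le S_J\big(4\Lambda^2/r_J+13\Lambda^3/h_J\big).
\]
Put $S_*=S_J/2$. For large $Q$ we have $S_*\ge Q$ and $34\Lambda\le M_*$. Finally, $\Lambda$, $1/r_J$ and $1/h_J$ are powers of $Q$ whose exponents depend only on $N$ and $s$. Hence a suitable $b=b(N,s)$ exists.
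\end{proof}

\begin{prop}\label{prop:small}
Let $s<N$ and $0<\beta\le1/b(N,s)$. For every nonempty closed $(K,s)$-homogeneous set $Y\subset\R^N$ there is a homeomorphism $\Phi$ satisfying \eqref{equ:main}, with $C=C(N,\beta,K,s)$.
\end{prop}
\begin{proof}
Put $\delta=S_*^{-1/\beta}\le Q^{-b}$ and $t_k=\delta^k$ for $k\in\Z$. Fix $j\ge1$ and let $\Phi_{-j}=t_{-j}^{-\beta}\,\id$. We define $\Phi_k$ for $-j\le k\le j$ so that it is $(t_k^{-\beta},M_*,t_k)$-regular along $Y$. Given $\Phi_k$, apply Proposition \ref{prop:step} to $t_k^{-\theta}\Phi_k(t_k\,\cdot)$ and $Y/t_k$, and scale back. This gives $\Phi_{k+1}=\Phi_k\circ\Psi_k$, where $\Psi_k$ is supported in $U_{t_k}(Y)$, moves points by at most $t_k$, and is $Q^b$-bi-Lipschitz. The constants below do not depend on $j$ or $k$.

All singular values of $D\Phi_k(x)$ are comparable to
\begin{equation}\label{equ:weight}
\big(\min\{t_{-j},\max\{d_E(x,Y),t_k\}\}\big)^{-\beta}.
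\end{equation}
This is clear if $d_E(x,Y)<t_k$ or $d_E(x,Y)\ge t_{-j}$. Otherwise $t_{l+1}\le d_E(x,Y)<t_l$ for some $-j\le l<k$. Then $\Phi_k=\Phi_l\circ\Psi_l$ near $x$ and $\Psi_l(x)\in U_{t_l}(Y)$, so the singular values are comparable to $t_l^{-\beta}$. In particular $\Phi_k$ is $Ct_k^{-\beta}$-Lipschitz. Hence $|\Phi_{k+1}-\Phi_k|\lesssim t_k^\theta$, and by summation $|\Phi_j-\Phi_k|\lesssim t_k^\theta$.

Let $x\ne y$, put $t=|x-y|$ and $d=d_E(x,Y)$, and suppose that $j$ is so large that $t_j\le t$ and $t+d\le t_{-j}$. The preimage of the segment $[\Phi_j(x),\Phi_j(y)]$ is a smooth path from $x$ to $y$. On its initial arc of length $t$, the weight \eqref{equ:weight} with $k=j$ is at least $(t+d)^{-\beta}$. Thus $|\Phi_j(x)-\Phi_j(y)|\gtrsim\Delta_{Y,\beta}(x,y)$. If $d\ge2t$, the reverse inequality follows by integrating \eqref{equ:weight} along $[x,y]$. If $d<2t$, choose $k$ with $t_k\le t<t_{k-1}$. Then
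\[
|\Phi_j(x)-\Phi_j(y)|\lesssim t_k^{-\beta}t+t_k^\theta\lesssim t^\theta\lesssim\Delta_{Y,\beta}(x,y).
\]

For each $j$, translate the last map $\Phi_j$ of the construction so that it fixes $0$. A subsequence of these maps converges at every rational point, and the limit satisfies \eqref{equ:main} there. Since $\Delta_{Y,\beta}$ is continuous and at most $|x-y|^\theta$, the limit extends to a map $\Phi$ satisfying \eqref{equ:main} everywhere. It is continuous, injective and proper. By invariance of domain, it is a homeomorphism of $\R^N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:snowflake}]
Restriction to $Y$ shows that (3) implies (2), and Lemma \ref{lemm:porous}(b) shows that (2) implies (1).

To prove that (1) implies (3), we first check that exponents multiply under composition. Suppose that $\Phi'$ satisfies \eqref{equ:main} for $(Y,\beta')$ and that $\Phi''$ satisfies it for $(Y',\beta'')$, where $Y'=\Phi'(Y)$. Write $\theta'=1-\beta'$, $t=|x-y|$ and $d=d_E(x,Y)$. For $z\in Y$ we have $|\Phi'(x)-\Phi'(z)|\simeq|x-z|^{\theta'}$. Hence $d_E(\Phi'(x),Y')\simeq d^{\theta'}$, and
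\[
|\Phi'(x)-\Phi'(y)|+d_E(\Phi'(x),Y')\simeq(t+d)^{\theta'}.
\]
It follows that
\[
|\Phi''(\Phi'(x))-\Phi''(\Phi'(y))|\simeq t\,(t+d)^{-\beta'-\theta'\beta''}.
\]
This is \eqref{equ:main} with snowflake exponent $1-\beta'-\theta'\beta''=(1-\beta')(1-\beta'')$.

Now let $Y$ be $(K,s)$-homogeneous with $s'=s/\theta<N$. Choose an integer $p$ so large that $\theta_1=\theta^{1/p}$ satisfies $1-\theta_1\le1/b(N,s')$. Suppose that, for some $0\le i<p$, we have a homeomorphism satisfying \eqref{equ:main} with snowflake exponent $\theta_1^i$; for $i=0$ take the identity. The image of $Y$ is closed and $(K_i,s/\theta_1^i)$-homogeneous, hence $(K_i,s')$-homogeneous. Proposition \ref{prop:small} applies to this image with $\beta=1-\theta_1$, and composition gives the exponent $\theta_1^{i+1}$. After $p$ steps we reach $\theta$. All constants depend only on $N,\beta,K,s$.
\end{proof}

\section{Optimal embeddings of Grushin spaces}\label{sec:embedding}

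\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lemm:metric}, $d_Y\simeq\Delta_{Y,\beta}$. If $N\ge n$ and $\dim_AY<\theta N$, regard $Y\subset\R^n$ as a subset of $\R^N$. This does not change $\Delta_{Y,\beta}$ on $\R^n$. The restriction to $\R^n$ of the map $\Phi$ in Theorem \ref{thm:snowflake} is the desired embedding.

Conversely, a bi-Lipschitz embedding is a continuous injection of $\R^n$ into $\R^N$, so $N\ge n$. On $Y$ we have $d_Y\simeq|\cdot|^\theta$, so $\dim_AY<\theta N$ by Lemma \ref{lemm:porous}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniform}]
By Lemma \ref{lemm:porous}(a), $Y$ is $(K,s)$-homogeneous with $s<n\le\theta N$, where $K$ and $s$ depend only on $n,\beta,H$. The first claim follows as in the preceding proof.

For the second, choose $\sigma$ with $\max\{n-1,\theta(N-1)\}<\sigma<n$, and put $\theta_0=(n-1)/\sigma$ and $\beta_0=1-\theta_0$. The hyperplane $\Pi=\{x_n=0\}$ has dimension $n-1<\theta_0n$. Let $\Phi:\R^n\to\R^n$ satisfy \eqref{equ:main} for $(\Pi,\beta_0)$, and put $Y=\Phi(\Pi)$. Then $\dim_AY=\sigma>\theta(N-1)$. By Theorem \ref{thm:main}, it remains only to verify the H\"older condition.

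We have $d_E(\Phi(x),Y)\simeq|x_n|^{\theta_0}$, and off $\Pi$ the local Lipschitz constant of $\Phi$ is at most $C|x_n|^{-\beta_0}$. So if a polygonal path $\gamma$ meets $\Pi$ in finitely many points, the Grushin length of $\Phi\circ\gamma$ is at most $C\int_\gamma|x_n|^{-\beta_1}ds_E$, where $\beta_1=\beta_0+\theta_0\beta=1-\theta\theta_0<1$. Given $x,y$ with $t=|x-y|$, let $\gamma$ be the segment $[x,y]$ if $|x_n|\ge2t$. Otherwise let $\gamma$ rise vertically to height $3t$, cross horizontally, and descend to $y$. In either case
\[
d_Y(\Phi(x),\Phi(y))\lesssim\frac t{(t+|x_n|)^{\beta_1}}\le\Big(\frac t{(t+|x_n|)^{\beta_0}}\Big)^{\theta}\simeq|\Phi(x)-\Phi(y)|^\theta,
\]
where the middle inequality uses $\beta_1-\theta\beta_0=\beta$.
\end{proof}

\section{The role of the H\"older condition}\label{sec:holder}

We begin with two observations. First, if $\dim_AY<\theta n$, the H\"older condition is automatic, and the Grushin space is bi-Lipschitz homeomorphic to $\R^n$. Indeed, take $\Phi$ from Theorem \ref{thm:snowflake} with $N=n$. By \eqref{equ:main}, $\Phi^{-1}$ is locally Lipschitz, and its pointwise Lipschitz constant at $\Phi(x)$ is at most $Cd_E(x,Y)^\beta$. Pulling back segments gives $d_Y(x,y)\lesssim|\Phi(x)-\Phi(y)|\lesssim|x-y|^\theta$.

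Second, the H\"older condition holds if and only if $Y$ is porous and the identity $(\R^n,d_E)\to(\R^n,d_Y)$ is quasisymmetric. One direction is Lemma \ref{lemm:porous}(a) together with \cite[Thm. 4.3]{Romney}. For the other, let $r=|x-y|$, choose $z\in B(x,r)$ with $d_E(z,Y)\ge cr$, and choose $z'$ with $|z-z'|=cr/2$. By quasisymmetry, $d_Y(z,x)+d_Y(z,y)\lesssim d_Y(z,z')\lesssim r^\theta$.

Theorem \ref{thm:example} thus says that porosity cannot be dropped from this pair of conditions. We use the following theorem of Laakso \cite{Laakso}: there are $\kappa>1$, a set $V_0\subset\R^2$ and a metric $d_0\simeq|\cdot|^\kappa$ on $V_0$ such that $(V_0,d_0)$ has no bi-Lipschitz embedding in Hilbert space. The passage from such a set to a weight is due to Semmes \cite{Semmes2}. We imitate that weight by a net of variable spacing.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Embeddability in Hilbert space with a given distortion is determined by finite subsets. So there are finite sets $V_j\subset V_0$ whose least Hilbert distortions tend to infinity. Dilate each $V_j$ so that it is $1$-separated, multiplying $d_0$ by the $\kappa$-th power of the dilation factor. Translate it into $B(R_je_1,R_j/10)\subset\R^n$, where $R_1\ge1$ and $R_{j+1}\ge10R_j$. On $V=\bigcup_{j\geq1}V_j$, declare the distance between points of $V_i$ and $V_j$, $i\ne j$, to be $C(R_i^\kappa+R_j^\kappa)$. For large $C$ this defines a metric $d_V\simeq|\cdot|^\kappa$, and $(V,d_V)$ embeds in no Euclidean space.

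Put
\[
u=1+d_E(\cdot,V),\qquad w=u^{\kappa-1},\qquad\tau=w^{-1/\beta}\le1 .
\]
These functions vary by bounded factors on balls of radius $3$. Let $Y$ be a maximal set whose distinct points satisfy $|y-y'|\ge\min\{\tau(y),\tau(y')\}$. Then $Y$ is closed and discrete, $d_E(x,Y)<\tau(x)$ for all $x$, and $B(x,3\tau(x))$ contains a bounded number of points of $Y$. We claim that $d_Y(x,y)\simeq\varphi_x(t)$, where $t=|x-y|$ and
\[
\varphi_x(t)=\begin{cases}t\,(t+d_E(x,Y))^{-\beta}&\text{if }t\le\tau(x),\\ t\,(t+u(x))^{\kappa-1}&\text{if }t>\tau(x).\end{cases}
\]

Suppose that $t\le\tau(x)$. On $[x,y]$, the function $d_E(\cdot,Y)^{-\beta}$ is bounded by a sum of boundedly many terms $|\cdot-y'|^{-\beta}$. So this segment has Grushin length at most $Ct^\theta$, and the claim follows as in Lemma \ref{lemm:metric}.

Suppose that $t>\tau(x)$. Cut $[x,y]$ into successive pieces $[z,z']$ of length $\tau(z)$, the last possibly shorter. Each has Grushin length at most $C\tau(z)^\theta=C\tau(z)w(z)$, and there is at least one full piece. Hence $d_Y(x,y)\lesssim\int_{[x,y]}w\,ds_E\lesssim\varphi_x(t)$.

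For the lower bound, note that $d_E(\cdot,Y)^{-\beta}\ge w$, and let $\gamma$ be a path from $x$ to $y$. If $t\le u(x)/2$, its initial arc of length $t$ gives $\int_\gamma w\,ds_E\gtrsim tw(x)\simeq\varphi_x(t)$. Otherwise put $x_0=x$, and let $x_{i+1}$ be the first point of $\gamma$ after $x_i$ at distance $u(x_i)/2$ from $x_i$. This process stops at some $x_k$ with $k\ge1$ and $|y-x_k|<u(x_k)/2$. Let $z_i\in V$ be nearest to $x_i$. Then $|z_i-z_{i+1}|\le3u(x_i)$, so the triangle inequality for $d_V$ gives
\[
\int_\gamma w\,ds_E\gtrsim\sum_{i<k}u(x_i)^\kappa\gtrsim u(x_0)^\kappa+|z_0-z_k|^\kappa+u(x_k)^\kappa\gtrsim t^\kappa\simeq\varphi_x(t).
\]
This proves the claim.

The two formulas for $\varphi_x$ are comparable at $t=\tau(x)$. Hence
\[
(t'/t)^\theta\lesssim\varphi_x(t')/\varphi_x(t)\lesssim(t'/t)^\kappa\qquad(0<t\le t'),
\]
and the identity $(\R^n,d_E)\to(\R^n,d_Y)$ is quasisymmetric. On the $1$-separated set $V$ we have $u=\tau=1$, so $d_Y\simeq|\cdot|^\kappa\simeq d_V$ there. Therefore $(\R^n,d_Y)$ embeds in no Euclidean space.
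\end{proof}

\end{document}
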